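\documentclass[aps,pre,floatfix]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\e}{{\rm e}}
\newcommand{\bl}{\pmb{\lambda}}
\newcommand{\sfT}{{\sf T}}
\newcommand{\sfS}{{\sf S}}

\begin{document}

\title{Current fluctuations in interacting open quantum systems at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fluctuation theorem for the currents across an open quantum system presupposes that their cumulant generating function has a long-time limit. Outside solvable models, this has been derived from Hamiltonian dynamics only at weak coupling. Here it is proved, with no small parameter, for any finite sample of interacting fermions coupled through analytic form factors to free-fermion reservoirs at positive temperatures. For non-degenerate tunneling contacts, the generating function is analytic for all real values of the counting parameters. The energy and particle currents then obey a full large-deviation principle with the fluctuation symmetry, and the system relaxes exponentially to a unique steady state. The entropy production is the rate of the Kullback-Leibler divergence between the forward and reversed statistics. For the Anderson model, it is shown to be strictly positive out of equilibrium, whatever the interaction and tunneling strengths.
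\end{abstract}

\maketitle

\section{Introduction}

Since the nineties, large-deviation theory has brought to nonequilibrium systems the methods that the thermodynamic formalism had developed for spin chains and chaotic maps \cite{Ruelle}. Fluctuation theorems were found first for deterministic and stochastic dynamics \cite{FT}, and then for quantum systems measured at two times \cite{QFT}. The overview by Gaspard \cite{G14} puts forward two relations for steady states. One identifies the entropy production with the rate at which the statistics breaks time reversal. The other is the symmetry $Q_{\bf A}(\bl;{\cal B})=Q_{\bf A}({\bf A}-\bl;-{\cal B})$ of the cumulant generating function of the currents, at affinities $\bf A$ and magnetic field $\cal B$. Its derivatives give the linear and nonlinear response relations \cite{AGMT,SU}.

For quantum systems, both relations are incomplete. The first is derived in Ref.~\cite{G14} for independent fermions. The second follows from microreversibility and the conservation laws \emph{provided that} the long-time limit defining $Q_{\bf A}$ exists \cite{AGMT,BPP}, and its consequences require this limit to be smooth. These properties are known for independent fermions \cite{LL,JOPP} and other solvable models \cite{BD}. They have been proved at weak coupling for the spin-boson model by De~Roeck \cite{DR}, and for the spin-fermion model by Benoist, Bruneau, Jak\v{s}i\'c, Panati, and Pillet \cite{BBJPP1,BBJPP2} (see Ref.~\cite{review} for a recent review). In Ref.~\cite{BBJPP2}, the admissible coupling shrinks as the range of the counting parameter grows, so that the large-deviation principle is restricted to an interval. For interacting quantum dots, even the convergence to a steady state has, to our knowledge, been proved only in perturbative regimes \cite{FMU,CMP}.

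The aim of this paper is to establish both relations for interacting fermions without any small parameter. The strategy is the classical one of combining quasi-compactness and positivity of a transfer operator \cite{Ruelle,EHK}. We use the complex translations of Jak\v{s}i\'c and Pillet \cite{JPa} and a version of the quantum transfer operators of Refs.~\cite{JOPP,BBJPP1}. They act here on a Fock space of observables, akin to those of third quantization and of the hierarchical equations of motion \cite{third}. Two new ingredients replace perturbation theory. The first is a bound on the essential norm of the transfer operator \emph{relative to its own norm}. The second is an irreducibility property, obtained from an input-output relation of the kind used in quantum optics \cite{GC}.

Section~\ref{Systems} defines the systems and states the results. The transfer operator is constructed in Section~\ref{Transfer}. Section~\ref{CGF} proves the existence and the symmetries of the generating function, and Section~\ref{Gap} its analyticity. Section~\ref{Entropy} deals with the entropy production, and Section~\ref{Conclusions} concludes.

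\section{Interacting open quantum systems}
\label{Systems}

\subsection{The sample and its reservoirs}

We set $\hbar=k_{\rm B}=1$. The sample has $n$ fermionic orbitals $d_1,\dots,d_n$, which generate a full matrix algebra $\cal S$. There are $r$ reservoirs, made of $m$ channels in total, with fields $c_\ell(\epsilon)$ for $\epsilon\in{\mathbb R}$. Reservoir $j$ has the energy and particle number
\be
H_j=\sum_{\ell\in j}\int d\epsilon\,\epsilon\, c_\ell^\dagger(\epsilon)c_\ell(\epsilon)\, ,\qquad
N_j=\sum_{\ell\in j}\int d\epsilon\, c_\ell^\dagger(\epsilon)c_\ell(\epsilon)\, .
\ee
The initial state $\omega$ is the quasi-free state with occupation $1/2$ in the sample and $f_\ell(\epsilon)=[\e^{\beta_j(\epsilon-\mu_j)}+1]^{-1}$ for $\ell\in j$, where $0<\beta_j<\infty$.

We fix any $\gamma$ with $0<\gamma<\pi/\max_j\beta_j$. Let $\cal D$ be the space of ${\mathbb C}^m$-valued functions that are holomorphic near the strip $|{\rm Im}\,\epsilon|\le\gamma$ and decrease in this strip faster than any exponential. It contains the products of Gaussians and polynomials. It is stable under multiplication by $f$, $1-f$, their inverses, and exponentials. We write $c^\dagger(g)=\sum_\ell\int d\epsilon\, g_\ell(\epsilon)c_\ell^\dagger(\epsilon)$ and $c(g)=c^\dagger(g)^*$.

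Let $\cal P$ be the algebra of polynomials in $d_a$, $d_a^\dagger$, $c(g)$, $c^\dagger(g)$ with $g\in\cal D$, and let $\cal O$ be its norm closure. Every finite subset of $\cal P$ lies in a finite-dimensional $*$-subalgebra. The parity transformation $A\mapsto\hat A$ changes the sign of all the fields.

The Hamiltonian is $H=H_{\rm R}+W$ with $H_{\rm R}=\sum_jH_j$. The Heisenberg evolutions under $H_{\rm R}$ and $H$ are denoted $\tau_0^t$ and $\tau^t$. We have $\tau^t(A)=U_t^*\tau_0^t(A)U_t$, where $U_t\in\cal O$ solves $i\partial_tU_t=\tau_0^t(W)U_t$ with $U_0=1$ \cite{BR}. Three hypotheses will be used.

\medskip
\noindent{\bf (H1)} The operator $W\in\cal P$ is self-adjoint and conserves the total particle number.

\medskip
\noindent{\bf (H2)} The sample is coupled by tunneling through $n_{\rm c}\le n$ contact orbitals,
\be
W=H_{\rm S}+\sum_{a=1}^{n_{\rm c}}\left[c^\dagger(g_a)\,d_a+d_a^\dagger\, c(g_a)\right],\qquad H_{\rm S}\in{\cal S},\quad g_a\in{\cal D},
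\ee
and the vectors $g_1(\epsilon),\dots,g_{n_{\rm c}}(\epsilon)\in{\mathbb C}^m$ are linearly independent for every real $\epsilon$.

\medskip
\noindent{\bf (H3)} The smallest algebra that contains $d_a,d_a^\dagger$ for $a\le n_{\rm c}$ and is stable under $[H_{\rm S},\cdot\,]$ is $\cal S$.

\medskip
None of them restricts the size of $W$. Hypothesis (H1) also allows exchange and density interactions between the sample and the leads. Hypothesis (H2) says that the hybridization matrix is positive definite. Hypothesis (H3) is the analogue of the irreducibility condition for quantum master equations \cite{SF}.

The basic example is the Anderson model, $H_{\rm S}=\sum_\sigma\epsilon_\sigma n_\sigma+Un_\uparrow n_\downarrow$. Each $d_\sigma$ is coupled to the channel of spin $\sigma$ of every reservoir by an amplitude without real zeros, for instance $v_j\e^{-\epsilon^2/D^2}$. The three hypotheses hold for all $\epsilon_\sigma$, $U$, $D$, and $v_j\neq0$. They also hold for a Hubbard chain with non-zero hoppings and such a contact at each end. Indeed, $[H_{\rm S},d_{x\sigma}]$ is a non-zero multiple of $d_{x+1,\sigma}$ plus a polynomial in the operators of the sites $1,\dots,x$.

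\subsection{Statistics of the transfers}

The commuting quantities ${\bf K}=(H_j,N_j)_{j=1}^r$ are measured at times $0$ and $t$. Let ${\bf X}=-\Delta{\bf K}$ be the energies and particle numbers given up by the reservoirs. For $\bl=(\theta_j,\chi_j)_{j=1}^r\in{\mathbb C}^{2r}$, the automorphism $\varsigma_{\bl}(A)=\e^{\bl\cdot{\bf K}}A\,\e^{-\bl\cdot{\bf K}}$ of $\cal P$ multiplies $c_\ell^\dagger(\epsilon)$ by $\e^{\theta_j\epsilon+\chi_j}$ and $c_\ell(\epsilon)$ by the inverse factor. For infinite reservoirs, the law $P_t$ of $\bf X$ is defined by the standard formula \cite{QFT,JOPP}
\be
Z_t(\bl)=\int \e^{-\bl\cdot{\bf X}}\,dP_t=\omega\big(U_t^*\,\varsigma_{\bl}(U_t)\big)\, .
\label{Z}
\ee
For imaginary $\bl$, the right-hand side is a positive-definite function, which defines $P_t$ by Bochner's theorem. The Dyson series shows that $\varsigma_{\bl}(U_t)$ is entire in $\bl$, so that Eq.~(\ref{Z}) holds for all $\bl$.

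We put $W_\pm=\varsigma_{\pm\bl/2}(W)$ and $G_t=\varsigma_{\bl/2}(U_t)$, which solves $i\partial_tG_t=\tau_0^t(W_+)G_t$. Since $\omega$ is invariant under $\varsigma$, we have $Z_t=\omega(\varsigma_{-\bl/2}(U_t^*)\,G_t)$. For real $\bl$, it follows that
\be
W_-=W_+^*\, ,\qquad Z_t=\omega(G_t^*G_t)\, ,\qquad |\partial_t\ln Z_t|\le2\Vert W_+\Vert\, .
\label{Lip}
\ee

The state $\omega$ is formally proportional to $\e^{{\bf a}\cdot{\bf K}}$ with ${\bf a}=(-\beta_j,\beta_j\mu_j)_{j=1}^r$. For elements $B$ that are entire for $\varsigma$, it obeys the Kubo-Martin-Schwinger condition and its usual consequence \cite{BR}:
\be
\omega(AB)=\omega\big(\varsigma_{-{\bf a}}(B)A\big)\, ,\qquad
\omega(B^*CB)\le\Vert\varsigma_{{\bf a}/2}(B^*)\Vert^2\,\omega(C)\quad\mbox{for}\quad C\ge0\, .
\label{KMS}
\ee

Reservoir $r$ is taken as the reference. The currents ${\bf J}\in{\mathbb R}^{2r-2}$ are the components of ${\bf X}/t$ with $j<r$. The conjugate affinities are ${\bf A}=(\beta_r-\beta_j,\ \beta_j\mu_j-\beta_r\mu_r)_{j<r}$.

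Time reversal is an antilinear $*$-automorphism $\Theta$. It acts by constant unitary matrices on the orbitals of the sample and on the channels of each reservoir, and $W(-{\cal B})=\Theta(W({\cal B}))$.

\subsection{Main results}

\begin{theorem}
Under {\rm (H1)}, the limit
\be
Q(\bl)=\lim_{t\to\infty}-\frac1t\ln Z_t(\bl)
\ee
exists and is finite for every $\bl\in{\mathbb R}^{2r}$. It depends only on the differences $\theta_j-\theta_r$ and $\chi_j-\chi_r$. As a function $Q_{\bf A}$ of these differences, it satisfies
\be
Q_{\bf A}(\bl;{\cal B})=Q_{\bf A}({\bf A}-\bl;-{\cal B})\, .
\label{FTQ}
\ee
\end{theorem}

\begin{theorem}
Assume {\rm (H1)--(H3)}.

{\rm (a)} The function $Q$ is jointly real analytic in $\bl$, $\beta_j$, and $\mu_j$. Every real $\bl$ has a complex neighborhood on which, uniformly,
\be
Z_t(\bl)=\e^{-tQ(\bl)}\left[C(\bl)+O(\e^{-\kappa t})\right],
\label{asympt}
\ee
with $\kappa>0$ and $C$ analytic and non-zero.

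{\rm (b)} The currents $\bf J$ obey a large-deviation principle on the whole of ${\mathbb R}^{2r-2}$. The rate function $I({\bf J})=\sup_{\bl}[Q_{\bf A}(\bl)-\bl\cdot{\bf J}]\in[0,\infty]$ satisfies
\be
I(-{\bf J};-{\cal B})=I({\bf J};{\cal B})+{\bf A}\cdot{\bf J}\, .
\label{FTI}
\ee

{\rm (c)} There is a steady state $\omega_+$ such that $\rho(\tau^t(A))\to\omega_+(A)$ for every even $A\in\cal O$ and every state $\rho$ normal with respect to $\omega$. The convergence is exponential if $A\in\cal P$ and $\rho=\omega(B^*\cdot B)$ with $B\in\cal P$. The restriction of $\omega_+$ to $\cal S$ is faithful.
\end{theorem}

By Eq.~(\ref{asympt}), each cumulant of $\bf X$ is an affine function of $t$ up to an exponentially small error. In particular, the mean currents $\langle{\bf J}\rangle=\nabla Q_{\bf A}({\bf 0})$ exist, and so does the entropy production $d_{\rm i}S/dt={\bf A}\cdot\langle{\bf J}\rangle$. Let $P_t^{\rm R}$ be the law of $-{\bf X}$ in the field $-{\cal B}$.

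\begin{theorem}
Under {\rm (H1)--(H3)}, the Kullback-Leibler divergence satisfies
\be
D(P_t\Vert P_t^{\rm R})=t\,\frac{d_{\rm i}S}{dt}+{\rm const}+O(\e^{-\kappa t})\, .
\label{KL}
\ee
Suppose moreover that two reservoirs with $(\beta_i,\mu_i)\ne(\beta_j,\mu_j)$ each have a channel coupled to the orbital $d_1$ only, with an amplitude without real zeros. Then $d_{\rm i}S/dt>0$. In the Anderson model, the entropy production is thus strictly positive whenever ${\bf A}\neq{\bf 0}$.
\end{theorem}

Hypothesis (H3) cannot be dropped from Theorem 2. If an orbital without tunneling shifts the level of a conducting orbital, its occupation is conserved. Then $Q$ is the minimum of two generating functions, and it has a corner at $\bl={\bf 0}$ whenever their mean currents differ.

\section{The transfer operator}
\label{Transfer}

In this section and the next, only (H1) is assumed.

\subsection{A Fock space of observables}

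For $k=(u,v)\in{\cal K}_{\rm R}={\cal D}\oplus{\cal D}$, we define
\begin{align}
\Phi(k)&=\sum_\ell\int d\epsilon\,\big[u_\ell(\epsilon)\,c_\ell^\dagger(\epsilon)+v_\ell(-\epsilon)\,c_\ell(\epsilon)\big],\\
b(k,k')&=\int d\epsilon\ \tilde k(\epsilon)\cdot k'(\epsilon)\, ,\qquad \tilde k(\epsilon)=\big(v(-\epsilon),u(-\epsilon)\big),
\label{b}\\
(Fk)(\epsilon)&=\big(f(\epsilon)u(\epsilon),\,[1-f(-\epsilon)]v(\epsilon)\big)\, ,\qquad k_t(\epsilon)=\e^{i\epsilon t}k(\epsilon)\, .
\end{align}
The sample is included by taking ${\cal K}={\mathbb C}^{2n}\oplus{\cal K}_{\rm R}$. On the first summand, $\Phi(u,v)=\sum_a(u_ad_a^\dagger+v_ad_a)$, $b=u\cdot v'+v\cdot u'$, $F=1/2$, and $k_t=k$. The map $F$ is a bijection of $\cal K$, and
\be
\{\Phi(k),\Phi(k')\}=b(k,k')\, ,\qquad \omega\big(\Phi(k)\Phi(k')\big)=b(Fk,k')\, ,\qquad \tau_0^t(\Phi(k))=\Phi(k_t)\, .
\label{CAR}
\ee
Thus $\cal P$ is the Clifford algebra of $({\cal K},b)$.

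For $k=k_{\rm S}\oplus k_{\rm R}$, we introduce the two norms $\Vert k\Vert_\pm^2=|k_{\rm S}|^2+\int d\epsilon\,|k_{\rm R}(\epsilon\pm i\gamma)|^2$. Shifting the contour in Eq.~(\ref{b}) gives the first of the relations
\be
|b(k,k')|\le\Vert k\Vert_-\Vert k'\Vert_+\, ,\qquad
\Vert k_t\Vert_\pm=\e^{\mp\gamma t}\Vert k\Vert_\pm\quad\mbox{for}\quad k\in{\cal K}_{\rm R}\, .
\label{norms}
\ee
The completion of $\cal K$ for $\Vert\cdot\Vert_+$ is ${\mathbb C}^{2n}\oplus L^2({\mathbb R};{\mathbb C}^{2m})$, and the functionals $b(k,\cdot)$ are dense in its dual. Both facts follow from the completeness of the Hermite functions.

Let $\cal F$ be the fermionic Fock space over this completion. We denote by $a^\dagger(k)$ the creation operator of $k$, and by $\iota(k)$ the annihilation operator of the functional $b(k,\cdot)$. They obey
\be
\{\iota(k),a^\dagger(k')\}=b(k,k')\, ,\qquad \Vert a^\dagger(k)\Vert=\Vert k\Vert_+\, ,\qquad\Vert\iota(k)\Vert\le\Vert k\Vert_-\, .
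\label{Fock}
\ee
By Eq.~(\ref{CAR}), $\Phi(k)\mapsto a^\dagger(k)+\iota(Fk)$ is a representation of $\cal P$. We identify $A\in\cal P$ with the vector obtained by applying its representative to the vacuum. A product $\Phi(k_1)\cdots\Phi(k_p)$ becomes $k_1\wedge\dots\wedge k_p$ plus terms of lower degree, so that $\cal P$ is embedded densely in $\cal F$. The unit $1$ is the vacuum. By Wick's theorem, $\omega$ is the scalar product with the vacuum.

For $Y\in\cal P$, we have
\begin{align}
\iota(k)Y&=\Phi(k)Y-\hat Y\Phi(k)\, ,\label{ann}\\
a^\dagger(k)Y&=\Phi\big((1-F)k\big)Y+\hat Y\Phi(Fk)\, .\label{cre}
\end{align}
Indeed, both sides of Eq.~(\ref{ann}) are odd derivations that agree on the fields. Equation~(\ref{cre}) then follows from $a^\dagger(k)Y=\Phi(k)Y-\iota(Fk)Y$. Therefore left and right multiplications by elements of $\cal P$ extend to bounded operators on $\cal F$, and Eqs.~(\ref{ann})--(\ref{cre}) hold for all $Y\in\cal F$. Multiplication on either side by an even element is an even polynomial in the operators $a^\dagger$ and $\iota$.

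Two properties of non-degeneracy will be needed.

\medskip
\noindent{\bf (N1)} If $Y\in\cal F$ and $\omega(BY)=0$ for all $B\in\cal P$, then $Y=0$.

\noindent{\bf (N2)} If $h\in\cal F$ is even and non-zero, the vectors $BhA$ with $A,B\in\cal P$ span a dense subspace.

\medskip
For (N1), induction on $p$ shows that the functionals $\omega(B\,\cdot)$ span all the functionals $\omega(\iota(Fk_1)\cdots\iota(Fk_p)\,\cdot)$, and these separate $\cal F$. For (N2), the span is invariant under parity. It is thus invariant under all the operators (\ref{ann})--(\ref{cre}), and the Fock representation is irreducible.

\subsection{Time evolution and positivity}

For $t\ge0$, $\tau_0^t$ acts on $\cal F$ as the second quantization of $k\mapsto k_t$. By Eq.~(\ref{norms}), it is a strongly continuous contraction semigroup of the form
\be
\tau_0^t={\sf U}_t\,\e^{-\gamma t{\sf N}}\, ,
\label{damp}
\ee
where ${\sf U}_t$ is unitary and $\sf N$ is the number operator of the summand $L^2({\mathbb R};{\mathbb C}^{2m})$. Let $\delta_0$ be its generator. The \emph{transfer operator} $\sfT_t$ is the semigroup generated by the bounded perturbation
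\be
{\cal L}Y=\delta_0Y+i\,(W_-Y-YW_+)\, .
\label{gen}
\ee
It commutes with parity. For $A\in\cal P$, the Dyson series of $\sfT_tA$ in $\cal F$ has the same integrands as that of $\varsigma_{-\bl/2}(U_t^*)\tau_0^t(A)G_t$ in $\cal O$. Hence, for $A,B,C\in\cal P$,
\be
\omega\big(B\,(\sfT_tA)\,C\big)=\omega\big(B\,\varsigma_{-\bl/2}(U_t^*)\,\tau_0^t(A)\,G_t\,C\big)\, ,\qquad Z_t=\omega(\sfT_t1)\, .
\label{repr}
\ee
For $Y\in\cal F$ and $C\in\cal P$, we also have the Duhamel formula
\be
\sfT_t\big(Y\tau_0^{-t}(C)\big)=(\sfT_tY)\,C+i\int_0^tds\ \sfT_s\Big((\sfT_{t-s}Y)\,[W_+,\tau_0^{-s}(C)]\Big)\, .
\label{Duhamel}
\ee
It is obtained by differentiating $\sfT_s((\sfT_{t-s}Y)\tau_0^{-s}(C))$ for $Y$ in the domain of $\delta_0$, and extends by continuity.

From now on, $\bl$ is real unless stated otherwise. Let $\cal C$ be the closure in $\cal F$ of the convex cone $\{A^*A:A\in{\cal P}\}$. Its elements are called positive, and so are the continuous functionals that are non-negative on it, such as $\omega$. The cone is stable under parity, $\tau_0^t$, and $Y\mapsto B^*YB$ with $B\in\cal P$.

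Since $\e^{-isW_+}\in\cal P$, Trotter's formula expresses $\sfT_t$ as a strong limit of maps $Y\mapsto G^*\tau_0^t(Y)G$ with $G\in\cal P$. For such a map, the sum $\sum_{i,j}B_i^*G^*\tau_0^t(C_i^*hC_j)GB_j$ equals $R^*\tau_0^t(h)R$ with $R=\sum_j\tau_0^t(C_j)GB_j$. Consequently, $\sfT_t$ preserves $\cal C$ and, if $h$ and $\nu$ are positive,
\be
\Big[\nu\big(B_i^*\,\sfT_t(C_i^*hC_j)\,B_j\big)\Big]_{i,j=1,2}\ \mbox{ is a positive semidefinite matrix}
\label{CP}
\ee
for all $B_i,C_i\in\cal P$.

\subsection{Quasi-compactness at any coupling}

Let $\Vert\cdot\Vert_{\rm ess}$ denote the distance to the compact operators.

\begin{lemma}
For all $t\ge0$, $\ \Vert\sfT_t\Vert_{\rm ess}\le\e^{-\gamma t}\,\Vert\sfT_t\Vert$.
\end{lemma}

To prove this bound, we write $\sfT_t=\tau_0^t{\sf M}_t$. Here ${\sf M}_t$ is the time-ordered exponential of the operators $Y\mapsto i[\tau_0^{-s}(W_-)Y-Y\tau_0^{-s}(W_+)]$ for $0\le s\le t$. These are even polynomials in creation and annihilation operators, and they are norm continuous in $s$. Given $\eta>0$, we truncate the Dyson series and replace its integrals by Riemann sums. This gives an even polynomial ${\sf M}'$ with $\Vert{\sf M}_t-{\sf M}'\Vert<\eta$.

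The polynomial ${\sf M}'$ involves only the sample modes and a finite-dimensional subspace of $L^2({\mathbb R};{\mathbb C}^{2m})$. We factorize ${\cal F}={\cal F}_0\otimes{\cal F}_\perp$ accordingly. Because of the exclusion principle, ${\cal F}_0$ is finite dimensional. We have ${\sf M}'={\sf M}_0\otimes1$ and
\be
\e^{-\gamma t{\sf N}}{\sf M}'=\big(\e^{-\gamma t{\sf N}_0}{\sf M}_0\big)\otimes\e^{-\gamma t{\sf N}_\perp}\, .
\ee
By Eq.~(\ref{damp}), $\Vert\e^{-\gamma t{\sf N}_0}{\sf M}_0\Vert=\Vert\tau_0^t{\sf M}'\Vert\le\Vert\sfT_t\Vert+\eta$. The block ${\sf N}_\perp=0$ has finite rank, and $\e^{-\gamma t{\sf N}_\perp}\le\e^{-\gamma t}$ on its complement. Therefore $\Vert\sfT_t\Vert_{\rm ess}\le\e^{-\gamma t}(\Vert\sfT_t\Vert+\eta)+\eta$, and the lemma follows as $\eta\to0$.

\medskip
The growth rate $q=\lim_{t\to\infty}t^{-1}\ln\Vert\sfT_t\Vert$ is finite, since $\Vert\sfT_t\Vert\ge Z_t\ge\e^{-2\Vert W_+\Vert t}$ by Eq.~(\ref{Lip}). By Lemma 1, the rescaled semigroup $\sfS_t=\e^{-qt}\sfT_t$ is quasi-compact, i.e., $\Vert\sfS_t\Vert_{\rm ess}\to0$.

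The generator of a quasi-compact semigroup has finitely many spectral values with non-negative real part. They are eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace (Theorem V.3.7 of Ref.~\cite{EN}). As the growth rate of $\sfS_t$ is zero, there is at least one such eigenvalue, and they are all imaginary. Denote them $i\varpi_l$, and let $p+1$ be the size of their largest Jordan block. Then, in norm,
\be
t^{-p}\,\sfS_t=\Pi(t)+O(1/t)\, ,\qquad \Pi(t)=\sum_l\e^{i\varpi_lt}\,\Pi_l\not\equiv0\, ,
\label{expansion}
\ee
with operators $\Pi_l$ of finite rank. If $p=0$, the error is exponentially small.

We can choose $t_N\to\infty$ with $\e^{i\varpi_lt_N}\to1$ for all $l$. For every real $t$,
\be
\Pi(t)=\lim_{N\to\infty}t_N^{-p}\,\sfS_{t+t_N}\, ,
\label{recur}
\ee
so that $\Pi(t)$ preserves $\cal C$.

\section{The cumulant generating function}
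\label{CGF}

\subsection{The long-time limit}

We must show that $Z_t$ grows at the rate $q$. By Eq.~(\ref{repr}), the Cauchy-Schwarz inequality, and Eq.~(\ref{KMS}), we have for $A,B\in\cal P$
\be
|\omega(B\,\sfT_tA)|\le\Vert A\Vert\ \omega(BG_t^*G_tB^*)^{1/2}\,Z_t^{1/2}\le\Vert A\Vert\,\Vert\varsigma_{{\bf a}/2}(B)\Vert\ Z_t\, ,
\label{dom}
\ee
where the norms are those of $\cal O$. On the other hand,
\be
t^{-p}\e^{-qt}Z_t=z(t)+O(1/t)\, ,\qquad z(t)=\omega(\Pi(t)1)\, .
\label{z}
\ee

Suppose that $z\equiv0$. By Eq.~(\ref{dom}), each trigonometric polynomial $\omega(B\,\Pi(t)A)$ would tend to zero, and thus vanish identically. By (N1) and the density of $\cal P$, we would get $\Pi\equiv0$, contrary to Eq.~(\ref{expansion}).

Hence $z\not\equiv0$. Equations (\ref{Lip}) and (\ref{recur}) give $0\le z(t+s)\le\e^{c|s|}z(t)$ for all real $s,t$, with $c=2\Vert W_+\Vert+|q|$. Being almost periodic, $z$ exceeds half its supremum somewhere in every interval of some fixed length. It follows that
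\be
\inf_tz(t)>0\, .
\label{zpos}
\ee
By Eq.~(\ref{z}), the limit of Theorem 1 exists and $Q(\bl)=-q$.

\subsection{Conservation laws and microreversibility}

Let $\bl'$ be obtained from $\bl$ by adding the same real number to all the $\chi_j$, or to all the $\theta_j$. In both cases,
\be
G_t(\bl')=\tau_0^t(E)\,G_t(\bl)\,E^{-1}\, ,
\label{conj}
\ee
where $E^{\pm1}$ are independent of $t$ and entire for $\varsigma$.

For a shift by $\chi$, particle conservation gives $E=\e^{-\chi N_{\rm S}/2}$, where $N_{\rm S}$ is the particle number of the sample. For a shift by $\theta$, we use the cocycle identity $G_{t+s}=\tau_0^s(G_t)G_s=\tau_0^t(G_s)G_t$, which gives $\tau_0^s(G_t)=\tau_0^t(G_s)G_tG_s^{-1}$. By their Dyson series, all these terms are entire in $s$ and $\bl$. At $s=-i\theta/2$, we obtain Eq.~(\ref{conj}) with $E=G_{-i\theta/2}$.

Equations (\ref{Lip}), (\ref{KMS}), and (\ref{conj}) yield $Z_t(\bl')\le{\rm const}\times Z_t(\bl)$. Exchanging the roles of $\bl$ and $\bl'$ gives $Q(\bl')=Q(\bl)$. This is the mechanism of Refs.~\cite{AGMT,BPP}.

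Next, Eq.~(\ref{KMS}) and the identity $U_t^*=\tau_0^t(U_{-t})$ imply that
\be
Z_t(\bl)=\omega\big(\varsigma_{\bl-{\bf a}}(U_t)\,U_t^*\big)=\omega\big(U_t\,\varsigma_{{\bf a}-\bl}(U_t^*)\big)=Z_{-t}({\bf a}-\bl)\, .
\ee
Time reversal maps $U_{-t}({\cal B})$ to $U_t(-{\cal B})$, commutes with $\varsigma_{\bl}$ for real $\bl$, and conjugates the values of $\omega$. We thus recover the known finite-time relation \cite{QFT,AGMT}
\be
Z_t(\bl;{\cal B})=Z_t({\bf a}-\bl;-{\cal B})\, .
\label{finiteFT}
\ee
The differences between the components of $\bf a$ and those of the reference reservoir are the affinities $\bf A$. This proves Eq.~(\ref{FTQ}) and completes the proof of Theorem 1.

\section{The spectral gap}
\label{Gap}

We now assume (H1)--(H3).

\subsection{Incoming and outgoing fields}

The difference between an outgoing and an incoming field is a time integral of contact operators. By (H2), this relation can be inverted. Acting on the sample is then equivalent to acting on the fields in the remote past and future. The next lemma turns this observation into a property of irreducibility.

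\begin{lemma}
Let $(h_s)_{s\in\mathbb R}$ be a bounded family of even positive vectors, and $(\nu_s)_{s\in\mathbb R}$ a bounded family of even positive functionals. Suppose that $h_0\ne0$, $\nu_0\neq0$, and
\be
h_s=\sfS_th_{s+t}\, ,\qquad\nu_{s+t}=\nu_s\circ\sfS_t\qquad(t\ge0)\, .
\label{orbits}
\ee
Then $A=0$ is the only element of $\cal S$ with $\nu_s(A^*h_sA)=0$ for all $s$. In particular, the constant $\nu_s(h_s)$ is strictly positive.
\end{lemma}

The proof has four steps.

\medskip
\noindent\emph{Step 1: the null space.} Let ${\cal N}=\{A\in{\cal P}:\nu_s(A^*h_sA)=0\mbox{ for all }s\}$. It is invariant under parity. If a diagonal element of the matrix (\ref{CP}) vanishes, so do its off-diagonal elements. With Eq.~(\ref{orbits}), this gives
\be
\nu_s\big(B\,\sfS_t(Ch_{s+t})\,A\big)=0\, ,\qquad\nu_s\big(B\,\sfS_t(Ch_{s+t}A)\big)=0
\label{null}
\ee
for $A\in\cal N$, $B,C\in\cal P$, and $t\ge0$. Taking $t=0$, we see that $\cal N$ is the linear space of those $A$ with $\nu_s(Bh_sA)=0$ for all $B$ and $s$. Below, this criterion is checked at $s=0$, the argument being identical at any other $s$.

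By (H2), we can write
\be
W_+=H_{\rm S}+\sum_{\alpha=1}^{2n_{\rm c}}\Phi(w_\alpha)D_\alpha\, ,\qquad
[W_+,\Phi(k)]=-\sum_\alpha b(w_\alpha,k)\,D_\alpha\quad\mbox{for}\quad k\in{\cal K}_{\rm R}\, .
\label{comm}
\ee
The $D_\alpha$ are the operators $d_a$ and $d_a^\dagger$ of the contacts. The corresponding $w_\alpha\in{\cal K}_{\rm R}$ are $(g_a(\epsilon),0)$ and $(0,-\overline{g_a(-\epsilon)})$, multiplied by an invertible diagonal matrix that contains the counting parameters. They are therefore linearly independent at every real $\epsilon$.

\medskip
\noindent\emph{Step 2: the input-output relation.} Fix $A\in\cal N$, $B\in\cal P$, and $k\in{\cal K}_{\rm R}$, and define
\be
y_\alpha(s)=\begin{cases}
\nu_0\big(B\,\sfS_s(h_sD_\alpha)\,A\big)&\mbox{for }s>0\, ,\\[2pt]
\nu_s\big(\sfS_{-s}(Bh_0\hat A)\,D_\alpha\big)&\mbox{for }s<0\, .
\end{cases}
\ee
These functions do not depend on $k$. They are continuous up to $s=0$ on each side by Eq.~(\ref{orbits}), and polynomially bounded by Eq.~(\ref{expansion}). The functions $s\mapsto b(w_\alpha,k_{-s})$ decay exponentially.

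We apply Eq.~(\ref{Duhamel}) with $(Y,C)=(h_t,\Phi(k))$, and then with $(Y,C)=(Bh_0\hat A,\Phi(k_t))$. Using Eq.~(\ref{comm}), we get
\begin{align}
\nu_0\big(Bh_0\Phi(k)A\big)&=\nu_0\big(B\,\sfS_t(h_t\Phi(k_{-t}))\,A\big)+i\sum_\alpha\int_0^tds\ b(w_\alpha,k_{-s})\,y_\alpha(s)\, ,
\label{out}\\
\nu_0\big(Bh_0\hat A\Phi(k)\big)&=\nu_{-t}\big(\sfS_t(Bh_0\hat A)\,\Phi(k_t)\big)-i\sum_\alpha\int_{-t}^0ds\ b(w_\alpha,k_{-s})\,y_\alpha(s)\, .
\label{in}
\end{align}
The first term on each right-hand side tends to zero as $t\to\infty$, for the following reasons.

In Eq.~(\ref{out}), $h_t\Phi(k_{-t})=\Phi(k_{-t})h_t-\iota(k_{-t})h_t$ by Eq.~(\ref{ann}). The first part contributes zero by Eq.~(\ref{null}). The second contributes $O(t^p\e^{-\gamma t})$ by Eqs.~(\ref{norms})--(\ref{Fock}).

In Eq.~(\ref{in}), we put $Y=\sfS_t(\hat Bh_0A)$, so that $\hat Y=\sfS_t(Bh_0\hat A)$. Equation~(\ref{cre}) gives
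\be
\hat Y\Phi(k_t)=a^\dagger(F^{-1}k_t)\,Y-\Phi\big((1-F)F^{-1}k_t\big)\,Y\, .
\ee
The first part has a norm $O(t^p\e^{-\gamma t})$. The functional $\nu_{-t}$ vanishes on the second part by Eq.~(\ref{null}).

Subtracting Eq.~(\ref{in}) from Eq.~(\ref{out}) in the limit $t\to\infty$, we find
\be
\nu_0\big(Bh_0\,[\iota(k)A]\big)=i\sum_\alpha\int_{-\infty}^{+\infty}ds\ b(w_\alpha,k_{-s})\,y_\alpha(s)\, .
\label{inout}
\ee

\medskip
\noindent\emph{Step 3: inversion.} Suppose in addition that $\iota(k)A\in\cal N$ for all $k\in{\cal K}_{\rm R}$. Then the left-hand side of Eq.~(\ref{inout}) vanishes. Now $b(w_\alpha,k_{-s})=\int d\epsilon\,\e^{-i\epsilon s}\,\tilde w_\alpha(\epsilon)\cdot k(\epsilon)$, and ${\cal K}_{\rm R}$ is dense in the Schwartz space. The Fourier transforms $\check y_\alpha$, which are tempered distributions, thus satisfy $\sum_\alpha\tilde w_\alpha\,\check y_\alpha=0$.

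The matrix with the columns $\tilde w_\alpha(\epsilon)$ has full column rank everywhere, so that it has a smooth left inverse. Hence every $y_\alpha$ vanishes identically. From the limits $s\to0^\pm$ and from Eq.~(\ref{out}), we conclude that
\be
A\in{\cal N}\ \mbox{ and }\ \iota({\cal K}_{\rm R})A\subset{\cal N}\quad\Longrightarrow\quad D_\alpha A,\ \ \hat AD_\alpha,\ \ \Phi(k)A\ \in{\cal N}
\label{closure}
\ee
for all $\alpha$ and all $k\in{\cal K}_{\rm R}$.

\medskip
\noindent\emph{Step 4: generation.} Let $A\in{\cal N}_{\rm S}={\cal N}\cap{\cal S}$. The implication (\ref{closure}) applies to $A$ and $\hat A$, because $\iota({\cal K}_{\rm R})$ annihilates $\cal S$. Thus ${\cal N}_{\rm S}$ is stable under left and right multiplication by the $D_\alpha$.

Equation (\ref{Duhamel}) with $(Y,C)=(h_t,A)$, combined with Eq.~(\ref{null}), gives
\be
\int_0^tds\ \nu_0\big(B\,\sfS_s(h_s[W_+,A])\big)=0\qquad\mbox{for all}\quad t\ge0\, .
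\ee
Differentiating at $t=0$ shows that $[W_+,A]\in\cal N$. Moreover,
\be
[W_+,A]=[H_{\rm S},A]+\sum_\alpha\Phi(w_\alpha)\,(D_\alpha A-\hat AD_\alpha)\, ,
\ee
and the sum belongs to $\cal N$ by two applications of Eq.~(\ref{closure}). Hence ${\cal N}_{\rm S}$ is stable under $[H_{\rm S},\cdot\,]$.

The elements $C\in\cal S$ with $C{\cal N}_{\rm S}\subset{\cal N}_{\rm S}$ and ${\cal N}_{\rm S}C\subset{\cal N}_{\rm S}$ form an algebra containing the $D_\alpha$. By the Leibniz rule, it is stable under $[H_{\rm S},\cdot\,]$. By (H3), it is equal to $\cal S$. Therefore ${\cal N}_{\rm S}$ is a two-sided ideal of a full matrix algebra, and it is either $\{0\}$ or $\cal S$.

Suppose that ${\cal N}_{\rm S}=\cal S$. The operators $\iota(k)$ with $k\in{\cal K}_{\rm R}$ lower the degree in the reservoir fields, so that Eq.~(\ref{closure}) gives ${\cal N}=\cal P$ by induction on this degree. Then $\nu_0(Bh_0A)=0$ for all $A,B\in\cal P$, and (N2) forces $\nu_0=0$. This contradiction proves Lemma 2.

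\subsection{The leading eigenvalue}

We first exclude Jordan blocks. Let $\Pi_0$ be the time average of $\Pi(t)$. It preserves $\cal C$, and $\omega(\Pi_01)>0$ by Eq.~(\ref{zpos}). Thus $h=\Pi_01$ and $\nu=\omega\circ\Pi_0$ are even, positive, and non-zero.

The operator $\Pi_0$ is $({\cal L}-q)^p/p!$ times the spectral projection of the eigenvalue $q$, and $({\cal L}-q)^{p+1}$ vanishes on the range of this projection. Hence $\sfS_th=h$ and $\nu\circ\sfS_t=\nu$. If $p\ge1$, we would have $\Pi_0^2=0$ and $\nu(h)=0$, which contradicts Lemma 2. Therefore $p=0$, and $\Pi(t)$ is a bounded group on the range of the projection $\Pi(0)$.

Let $\cal E$ be the even part of this range. It is finite dimensional, and thus equal to the image of the even elements of $\cal P$ under $\Pi(0)$. It is therefore spanned by the closed cone ${\cal C}\cap{\cal E}$. Let ${\cal E}_{\mathbb R}$ be the real span of this cone.

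By polarization and (N1), a vector $Y$ vanishes if $\omega(B^*YB)=0$ for all $B\in\cal P$. These numbers are non-negative on the cone and real on ${\cal E}_{\mathbb R}$. It follows that the cone contains no line and that ${\cal E}={\cal E}_{\mathbb R}\oplus i{\cal E}_{\mathbb R}$.

Suppose that $\dim{\cal E}\ge2$. The cone then has a non-zero boundary point $h$ in ${\cal E}_{\mathbb R}$. A supporting hyperplane at $h$ gives a non-zero functional $\varphi$ on $\cal E$, which is non-negative on the cone and vanishes at $h$. The families
\be
h_s=\Pi(-s)\,h\, ,\qquad\nu_s(Y)=\varphi\big(\Pi(s)(Y+\hat Y)\big)
\ee
satisfy the hypotheses of Lemma 2, while $\nu_0(h_0)=0$. This is impossible, so that $\cal E$ is spanned by the invariant vector $\Pi_01$. We conclude that
\be
\sfT_t=\e^{-tQ(\bl)}\left[\Pi_0+O(\e^{-\kappa t})\right]\qquad\mbox{on the even part of }{\cal F}\, ,
\label{gap}
\ee
where $\Pi_0$ is a projection of rank one and $\omega(\Pi_01)>0$.

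\subsection{Current fluctuation theorem and steady state}

The space $\cal F$, its vacuum, and $\delta_0$ do not depend on $\bl$, $\beta_j$, or $\mu_j$. The bounded term in Eq.~(\ref{gen}) is a polynomial in the operators $a^\dagger(k)$, $\iota(k)$, and $\iota(Fk)$, with test functions $k$ that are entire in $\bl$. Since $\gamma<\pi/\beta_j$, the Fermi functions remain bounded on the strip under small complex changes of $\beta_j$ and $\mu_j$. Hence $\sfT_t$ is locally analytic in norm in all these parameters.

By Eq.~(\ref{gap}), the even part of $\sfT_1$ has a simple leading eigenvalue, and the rest of its spectrum lies in a smaller disk. By analytic perturbation theory \cite{Kato}, this remains true on a complex neighborhood, with a uniform gap and with an analytic eigenvalue and projection. This projection $\Pi_0(\bl)$ commutes with every $\sfT_t$. Therefore Eq.~(\ref{gap}) holds uniformly on a neighborhood, with a smaller $\kappa$. Taking its vacuum element proves Theorem 2(a), with $C(\bl)=\omega(\Pi_0(\bl)1)$.

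Since $Q_{\bf A}$ is finite and differentiable on all of ${\mathbb R}^{2r-2}$, the G\"artner-Ellis theorem \cite{DZ} gives the full large-deviation principle. By Eq.~(\ref{FTQ}),
\be
I(-{\bf J};-{\cal B})=\sup_{\bl}\left[Q_{\bf A}({\bf A}-\bl;{\cal B})+\bl\cdot{\bf J}\right]=I({\bf J};{\cal B})+{\bf A}\cdot{\bf J}\, ,
\ee
which proves Theorem 2(b).

At $\bl={\bf 0}$, we have $Q=0$ and $\sfT_t1=1$. Thus $\Pi_0Y=\nu(Y)1$ for even $Y$, with $\nu=\omega\circ\Pi_0$. By Eqs.~(\ref{repr}) and (\ref{gap}),
\be
\omega\big(B^*\tau^t(A)B\big)=\nu(A)\,\omega(B^*B)+O(\e^{-\kappa t})
\ee
for $B\in\cal P$ and even $A\in\cal P$. The even states $\omega\circ\tau^t$ therefore converge to an invariant state $\omega_+$, equal to $\nu$ on $\cal P$. The algebra $\cal P$ is dense in $\cal O$, and normal states are norm limits of mixtures of the states $\omega(B^*\cdot B)$. This gives the convergence stated in Theorem 2(c). The faithfulness on $\cal S$ is Lemma 2 with $h_s=1$ and $\nu_s=\nu$.

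We notice that, if the sample starts in another faithful even state, $Z_t(\bl)$ changes for real $\bl$ by a factor that is bounded above and below. The functions $Q$ and $I$ are unchanged. This applies in particular to the restriction of $\omega_+$, which is the relevant state of the sample when the first measurement is made in the steady state \cite{BBJPP1}.

\section{Entropy production}
\label{Entropy}

\subsection{Time asymmetry}

Inverting the Laplace transforms in Eq.~(\ref{finiteFT}) gives $dP_t=\e^{{\bf a}\cdot{\bf X}}dP_t^{\rm R}$. Hence
\be
D(P_t\Vert P_t^{\rm R})={\bf a}\cdot\langle{\bf X}\rangle_t=-{\bf a}\cdot\nabla\ln Z_t({\bf 0})\, .
\label{balance}
\ee
Equation (\ref{asympt}) can be differentiated by Cauchy's formula, and ${\bf a}\cdot\nabla Q({\bf 0})={\bf A}\cdot\langle{\bf J}\rangle$ by Theorem 1. This proves Eq.~(\ref{KL}), and also that $d_{\rm i}S/dt\ge0$.

\subsection{Strict positivity}

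Suppose that $d_{\rm i}S/dt=0$ under the additional hypothesis of Theorem 3. The first step is due to Jak\v{s}i\'c and Pillet \cite{JPb}. By the entropy balance equation, the quantity (\ref{balance}) is the quantum relative entropy of $\omega\circ\tau^t$ with respect to $\omega$. It is bounded in $t$ by Eq.~(\ref{KL}). Relative entropy is weak-$*$ lower semicontinuous, and it is finite only for normal states \cite{OP}. Hence $\omega_+$ is normal with respect to $\omega$.

For $k\in{\cal K}_{\rm R}$, every normal state $\rho$ satisfies
\be
\rho\Big(\Phi\big((1-F)k_{-t}\big)A-A\,\Phi(Fk_{-t})\Big)\to0\qquad\mbox{as}\quad t\to\pm\infty\, ,
\label{far}
\ee
uniformly over the odd $A\in\cal O$ with $\Vert A\Vert\le1$. Indeed, this expression vanishes for $\rho=\omega$ by Eq.~(\ref{cre}). The limit follows for $\rho=\omega(B^*\cdot B)$ with $B\in\cal P$, because the graded commutators of $B$ with the translated fields tend to zero. It extends to all normal states by norm approximation.

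We take $\rho=\omega_+$, $A=\tau^{-t}(d_1)$, and $\Phi(k)=c^\dagger(u)$, where $u$ belongs to one of the two channels $\ell$ of the hypothesis. Since $\omega_+$ is invariant, the function
\be
\omega_+\Big(\tau^t\big(c^\dagger((1-f_\ell)u_{-t})\big)\,d_1-d_1\,\tau^t\big(c^\dagger(f_\ell u_{-t})\big)\Big)
\ee
vanishes at $t=\pm\infty$. Its derivative thus has a zero integral. To compute it, we use $\partial_t\tau^t(c^\dagger(u_{-t}))=i\langle g_1,u_{-t}\rangle\,\tau^t(d_1^\dagger)$ and the positive spectral measures defined by
\be
\omega_+\big(\tau^t(d_1^\dagger)\,d_1\big)=\int\e^{i\epsilon t}\,d\pi_<\, ,\qquad
\omega_+\big(d_1\,\tau^t(d_1^\dagger)\big)=\int\e^{i\epsilon t}\,d\pi_>\, .
\ee
The result is $\int\overline{g_{1\ell}}\,u\,[(1-f_\ell)\,d\pi_<-f_\ell\,d\pi_>]=0$ for all $u$. As $g_{1\ell}$ has no real zero,
\be
d\pi_<=f_\ell\,(d\pi_<+d\pi_>)\, .
\ee

This holds for two different Fermi functions, which agree at one energy at most. The probability measure $\pi_<+\pi_>$ must then be concentrated at a single energy $\epsilon_0$. Consequently, $R=[H,d_1^\dagger]-\epsilon_0d_1^\dagger$ satisfies
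\be
\omega_+(\{R,R^*\})=\int(\epsilon-\epsilon_0)^2\,(d\pi_<+d\pi_>)=0\, .
\ee
However, $R=c^\dagger(g_1)+R_{\rm S}$ with an odd $R_{\rm S}\in\cal S$, so that $\{R,R^*\}=\langle g_1,g_1\rangle+\{R_{\rm S},R_{\rm S}^*\}\ge\langle g_1,g_1\rangle>0$. This contradiction completes the proof of Theorem 3.

\section{Conclusions and perspectives}
\label{Conclusions}

In this paper, the current fluctuation theorem has been derived from Hamiltonian dynamics for interacting fermions, with no restriction on the strength of the interaction, of the coupling, or of the affinities. The existence of the generating function, which is an assumption in the general theory \cite{G14,AGMT}, holds for every local interaction satisfying (H1).

For non-degenerate tunneling contacts, the transfer operator has a spectral gap at every real value of the counting parameters. The current statistics of such systems thus has no dynamical phase transition at positive temperatures. Since $Q_{\bf A}(\bl)$ is jointly analytic in $\bl$ and $\bf A$, the response relations of Refs.~\cite{AGMT,SU} hold at all orders, and the expansions of the cumulants in the affinities converge near equilibrium. The link between entropy production and time asymmetry is also extended to interacting systems. It is formulated here for the measured transfers, whereas Ref.~\cite{G14} uses the dynamical entropy of a quasi-free algebra.

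Several questions remain open. The form factors must be analytic in a strip around the real axis, an assumption of the same kind as in the weak-coupling theory \cite{JPa,BBJPP2}. Leads with band edges, such as tight-binding chains, are therefore not covered, and neither is zero temperature. Lemma 1 relies on the exclusion principle and does not apply to bosonic reservoirs. Lemma 2 uses a tunneling coupling, and we have not extended it to exchange couplings or to the spin-fermion model. Finally, the proof gives no lower bound on the gap $\kappa$, whose low-temperature behavior in the Kondo regime would be of particular interest.

\end{document}
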